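\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\CS}{{\rm CS}}
\newcommand{\cs}{{\rm cs}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\fK}{{\mathfrak K}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\hC}{{\widehat C}}
\newcommand{\hd}{{\widehat d}}
\newcommand{\Th}{\Theta^3_\Z}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\numberwithin{equation}{section}
\newtheorem{theorem-intro}{Theorem}
\newtheorem{cor-intro}{Corollary}
\newtheorem{theorem}[equation]{Theorem}
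\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\title{\large\bf Instanton Homomorphisms and Summands of the Homology Cobordism Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Integer-valued homomorphisms on the homology cobordism group are constructed from instanton Floer theory and its Chern--Simons filtration. They are used to show that Furuta's subgroup, spanned by the Brieskorn spheres $\Sigma(p,q,pqk-1)$, is a direct summand. It is also shown that, for every $g$, the quotient by all homology spheres of Heegaard genus at most $g$ has a $\Z^\infty$ summand. The same holds with the rank of the fundamental group in place of the genus. Finally, the gap theorem for Daemi's invariant $\Gamma_Y$ is extended to all integral homology spheres.
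\end{abstract}

\section{Introduction}

The Chern--Simons filtration detects many elements of the homology cobordism group $\Th$. Daemi's function $\Gamma_Y$ \cite{D}, the numbers $r_s(Y)$ of Nozaki, Sato and Taniguchi \cite{NST}, and the invariants of \cite{DISST} all record the filtration level at which a distinguished class appears. Under connected sum they satisfy only inequalities. They are therefore suited to finding subgroups, whereas finding summands calls for homomorphisms. In this paper we extract infinitely many homomorphisms to $\Z$ from the filtered theory. Some of them are constrained by the number of generators of the fundamental group.

\subsection{Statement of Results}

Let $Y$ be an integral homology sphere, and let $\fX(Y)$ be the space of conjugacy classes of non-trivial homomorphisms $\pi_1(Y)\to\SU(2)$.

\begin{definition}\label{iota}
The number $\iota(Y)$ is the least $g\geq0$ for which there is a continuous map
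\[{\rm Hom}(\pi_1(Y),\SU(2))\setminus\{1\}\longrightarrow\C^g\setminus\{0\}\]
taking conjugation by ${\rm diag}(z,z^{-1})$ to multiplication by $z^2$.
\end{definition}

This is an $S^1$-index of the kind used in critical point theory \cite{Be}. It satisfies
\begin{equation}\label{iota-bd}
\iota(Y)\leq{\rm rank}\,\pi_1(Y)\leq\text{Heegaard genus of }Y,\qquad
\iota(Y)\leq\tfrac12\dim\fX(Y)+2.
\end{equation}
For the first bound, use the upper right entries of the images of a generating set. They all vanish only for an abelian, hence trivial, representation. The last bound is obstruction theory, since the quotient of the domain by the circle is an $S^2$-bundle over $\fX(Y)$.

\begin{theorem-intro}\label{homs}
There are homomorphisms $\varphi_j,\psi_{t,\ell}:\Th\to\Z$, indexed by positive integers $j$ and positive real numbers $t,\ell$, with the following properties:
\begin{itemize}
\item[(i)] For fixed $Y$ and $t$, only finitely many $\psi_{t,\ell}(Y)$ are non-zero.
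\item[(ii)] $\varphi_j(Y)=0$ for $j>\iota(Y)$.
\end{itemize}
\end{theorem-intro}

We evaluate these homomorphisms on a class of Seifert fibered homology spheres $\Sigma(a_1,\dots,a_n)$, where $n\geq3$ and $a_i\geq2$. Put $a=a_1\cdots a_n$. By \cite{NZ}, the invariant of Fintushel and Stern \cite{FS85} is
\begin{equation}\label{R}
R(a_1,\dots,a_n)=2b-3,\qquad b=\frac1a+\sum_{i=1}^n\frac{\beta_i}{a_i},
\end{equation}
where $0<\beta_i<a_i$ and $\beta_ia/a_i\equiv-1$ mod $a_i$. The integer $b$ is at most $n-1$.

\begin{definition}
$\Sigma(a_1,\dots,a_n)$ is {\it extremal} if $n$ is odd and $b=n-1$.
\end{definition}

A Brieskorn sphere with three singular fibers is extremal exactly when $R>0$. This includes $\Sigma(p,q,pqk-1)$. There are infinitely many extremal spheres for each odd $n\geq3$ (Example \ref{sylvester}).

\begin{theorem-intro}\label{summand}
Any collection of extremal Seifert fibered homology spheres with distinct values of $(n-1)a_1\cdots a_n$ is a basis of a free direct summand of $\Th$.
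\end{theorem-intro}

\begin{cor-intro}
For coprime $p,q\geq2$, the spheres $\{\Sigma(p,q,pqk-1)\}_{k\geq1}$ span a $\Z^\infty$ summand of $\Th$.
\end{cor-intro}

The linear independence of these spheres is due to Furuta \cite{Fu} and Fintushel and Stern \cite{FS90}, and was reproved in \cite[Corollary 2]{D} and \cite{NST}. Fr{\o}yshov \cite{Fr} showed that $\Sigma(2,3,5)$ spans a summand. Dai, Hom, Stoffregen and Truong \cite{DHST} found the first $\Z^\infty$ summand of $\Th$, using involutive Heegaard Floer homology. That theory does not detect even the linear independence of Furuta's families; see \cite[Section 2.1]{Sa}.

Let $\Theta_g\subset\Th$ be the subgroup generated by all $Y$ with $\iota(Y)\leq g$. By \eqref{iota-bd}, it contains every homology sphere whose Heegaard genus, or whose rank of $\pi_1$, is at most $g$. A Seifert fibered homology sphere with $n$ singular fibers has a Heegaard splitting of genus $n-1$ \cite{BZ}, so it lies in $\Theta_{n-1}$.

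\begin{theorem-intro}\label{filtration}
The subgroups $\Theta_g$ have the following properties:
\begin{itemize}
\item[(i)] For every $g$, the map $(\varphi_j)_{j>g}:\Th/\Theta_g\to\bigoplus_{j>g}\Z$ has image of infinite rank. Hence $\Th/\Theta_g$ has a $\Z^\infty$ summand.
\item[(ii)] For odd $n\geq 3$, extremal spheres with $n$ singular fibers and distinct products $a_1\cdots a_n$ are linearly independent in $\Theta_{n-1}/\Theta_{n-2}$.
\end{itemize}
\end{theorem-intro}

\begin{cor-intro}\label{genus}
The quotient of $\Th$ by the homology spheres of Heegaard genus at most $g$, or of rank at most $g$, has a $\Z^\infty$ summand. If $Y$ is extremal with $n$ singular fibers, then the least Heegaard genus and the least rank in its homology cobordism class both equal $n-1$. Moreover, $Y$ is linearly independent of all Seifert fibered homology spheres with fewer singular fibers.
\end{cor-intro}

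The closest earlier result is \cite[Corollary 5]{D}: a Seifert fibered homology sphere with $R\geq5$ is not homology cobordant to an $\SU(2)$-non-degenerate one. That statement does not cover connected sums of non-degenerate spheres, all of which lie in $\Theta_2$. In other directions, $\Th$ is not generated by Seifert fibered spaces \cite{HHSZ}, or by graph manifolds \cite{MNT}. To my knowledge, it was not known whether homology spheres of Heegaard genus two generate $\Th$.

Daemi's corollary rests on the gap between consecutive values of $\Gamma_Y$ for non-degenerate $Y$ \cite[Theorem 2]{D}. The method behind Theorem \ref{homs}(ii) also removes that hypothesis.

\begin{theorem-intro}\label{gap}
Let $Y$ be any integral homology sphere. Let $\tau>0$ be the least positive difference between real lifts of critical values of its Chern--Simons functional. If $i$ and $m$ are positive integers and $4m>\dim\fX(Y)$, then
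\[\Gamma_Y(i+m)\geq\Gamma_Y(i)+\tau.\]
\end{theorem-intro}

The inequality on $m$ has to be strict. An extremal sphere with $n\geq5$ has $\dim\fX(Y)\leq2n-6$, while $\Gamma_Y(1)=\Gamma_Y(\frac{n-1}2)<\infty$ by \cite[Theorem 6]{D}.

\subsection{Outline of Contents}

Section \ref{review} recalls the singular instanton complexes of Daemi and Scaduto, for which a filtered connected sum theorem is available. As in \cite{DISST,IPT}, they are applied to an unknot in $Y$. Theorem \ref{homs} is proved in Section \ref{construction}, Theorems \ref{summand} and \ref{filtration} in Section \ref{seifert}, and Theorem \ref{gap} in Section \ref{Gamma}.

Several ideas are borrowed. The core of a complex is an analogue of the connected complex of \cite{HHL}. The $\varphi_j$ are modelled on the knot concordance homomorphisms of \cite{DHST2}, and the parameter $t$ on the invariant $\Upsilon$ of \cite{OSS}. Additivity is proved by a partial trace argument in the spirit of Benson and Carlson \cite{BC}, which avoids any classification of complexes. Theorem \ref{homs}(ii) is a Lusternik--Schnirelmann estimate, and plays the role of the torsion bound on bridge number in \cite{JMZ}. Proposition \ref{FS} adapts the argument of \cite{FS85} and \cite[Section 4]{D}.

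\section{A Review of Singular Instanton Floer Homology}\label{review}

\subsection{Chain Complexes and Cobordism Maps}

The material of this subsection is from \cite[Sections 2, 3, 6, 7]{DS}, which builds on \cite{KM93,KM11}. We use rational coefficients, and set the variable $T$ of \cite{DS} equal to $1$.

Let $K$ be an oriented based knot in $Y$. Consider $\SU(2)$-connections singular along $K$ with traceless meridional holonomy. Exactly one flat connection $\theta$ is reducible, and it is non-degenerate. So the space $\fX(Y,K)$ of irreducible flat connections is compact. At the base point the adjoint bundle splits into a real line and a complex line. The latter defines a line bundle $\bL$ on spaces of irreducible connections.

For a connection $A$ in dimension four, put $\kappa(A)=\frac1{8\pi^2}\int\tr(F_A\wedge F_A)$, using the traceless curvature. We call $\cE(A)=2\kappa(A)$ the {\it energy}. The functional $\CS$ is normalized so that $\CS(\theta)=0$ and $\cE(z)\equiv\CS(\alpha)-\CS(\beta)$ mod $\Z$ for a path $z$ from $\alpha$ to $\beta$. The number $\ind(z)-4\cE(z)$ depends only on $\alpha$ and $\beta$, and a bubble has energy at least $1$. The set $\fK\subset\R$ of lifts of critical values is finite modulo $\Z$.

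A holonomy perturbation $\pi$ is {\it admissible} if it vanishes near $\theta$, the other critical points are irreducible and non-degenerate, and all trajectory spaces are regular. There are arbitrarily small admissible perturbations. Let $C$ be generated by the irreducible critical points, and let $\chi C$ be a copy of $C$ with its grading raised by one. The {\it $\mathcal S$-complex} is $\widetilde C=C\oplus\chi C\oplus\langle\theta\rangle$, where $\theta$ has degree zero and
\[
\widetilde d\alpha=d\alpha+\chi v\alpha+\delta_1(\alpha)\theta,\qquad
\widetilde d\chi\alpha=-\chi d\alpha,\qquad
\widetilde d\theta=\chi\delta_2(1).
\]
We also regard $\chi$ as an operator which kills $\chi C$ and $\theta$.

Write $\breve\cM_i$ for the $i$-dimensional spaces of unparametrized trajectories. The maps $d$, $\delta_1$, $\delta_2$ count points of $\breve\cM_0$. The entries of $v$ are the degrees of maps $H:\breve\cM_1\to S^1$. Here $H$ is the holonomy of $\bL$ along $\R\times\{\text{base point}\}$, modified so that it is $1$ on $\breve\cM_0$ and remains multiplicative under breaking at irreducible critical points. Each path $z$ is weighted by $\lambda^{\cE(z)}$, where $\lambda$ is a formal variable.

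A {\it morphism of level $\epsilon$} is a chain map which preserves the grading lifted to $\Z$, commutes with $\chi$, has coefficient $1$ from $\theta$ to $\theta$, and raises $\CS$ by at most $\epsilon$. The last condition says that all its exponents of $\lambda$ are at least $-\epsilon$. We use the following part of the theorem that the enriched $\mathcal S$-complex defines a homomorphism from the homology concordance group to a local equivalence group.

\begin{theorem}[{\cite[Sections 6, 7]{DS}; see also \cite[Section 5]{DISST}}]\label{input}
Fix metrics, sequences of admissible perturbations tending to zero, and $\epsilon>0$. Far enough along the sequences, there are morphisms of level $\epsilon$ in both directions
\begin{itemize}
\item[(i)] between $\widetilde C(Y,K)$ and $\widetilde C(Y',K')$, if the pairs are homology concordant;
\item[(ii)] between $\widetilde C(Y\#Y',K\#K')$ and $\widetilde C(Y,K)\otimes\widetilde C(Y',K')$.
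\end{itemize}
On the tensor product, $\widetilde d$ and $\chi$ act by the graded Leibniz rule.
\end{theorem}

\subsection{Rounded Equivariant Complexes}

If $\pi$ is small, the value of $\CS$ at each perturbed critical point is close to a unique unperturbed critical value. Replace it by that value, and call the resulting energies {\it rounded}. From now on all exponents of $\lambda$ are rounded. They lie in a fixed closed discrete set, and before rounding they were bounded below by a number tending to zero. So for small perturbations all exponents in $\widetilde d$, and in the maps of Theorem \ref{input}, are non-negative. We write $d_0$ and $v_0$ for the coefficients of $\lambda^0$ in $d$ and $v$. They act on the rational span $C_\Q$ of the irreducible critical points.

\begin{lemma}\label{low}
Fix a neighborhood of $\fX(Y,K)$ in the configuration space of $[-1,1]\times Y$. For small $\pi$, a trajectory of rounded energy zero is either constant at $\theta$, or has irreducible limits and has all its translates in this neighborhood. In particular, $\delta_1$ and $\delta_2$ involve only positive powers of $\lambda$.
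\end{lemma}
\begin{proof}
As $\pi\to0$, the drop of the perturbed functional along such trajectories tends to zero. So does the gradient of the perturbation, uniformly. Hence the $L^2$ norm of the curvature on $[s-2,s+2]\times Y$ tends to zero uniformly in $s$. By Uhlenbeck compactness and elliptic regularity, every translate is close to a flat connection. Since $\theta$ is isolated and $\R$ is connected, the translates are either all close to $\fX(Y,K)$ or all close to $\theta$. In the second case both limits are $\theta$ and the drop is zero.
\end{proof}

Let $\cR=\Q[x][\lambda^r:r\geq0]$, graded by {\it weights} $w(x)=\frac12$ and $w(\lambda^r)=r$. Its weight spaces are finite dimensional, and the weight zero space is $\Q$. The ideal generated by the $\lambda^s$ with $s>r$ is denoted by $\lambda^{>r}$.

By a {\it complex} we mean a finitely generated free $\cR$-module, graded by parity and weight, with an odd differential of weight $\frac14$. A {\it map} is an even chain map of weight zero. For a complex $D$, let $\overline D=D/\lambda^{>0}D$, which is a complex over $\Q[x]$.

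\begin{definition}
A complex $D$ is {\it local} if $H(\overline D\otimes\Q(x))$ is one-dimensional and even. A map between local complexes is {\it local} if it is non-zero on this homology. Two local complexes are {\it locally equivalent} if there are local maps in both directions. The {\it order} $\ord(D)$ is the least $k\geq0$ such that $x^k$ kills the torsion of $H(\overline D)$.
\end{definition}

A local complex has Euler characteristic $1$. By the K\"unneth formula, tensor products of local complexes and of local maps are local, and $\ord(D\otimes D')\leq\max(\ord D,\ord D')$.

Let $\hC^\pi(Y,K)$ be the free $\cR$-module on the generators of $\widetilde C$, with differential $\hd=x\chi-\widetilde d$. The weights are $w(\theta)=0$, $w(\alpha)=\cE(z)-\frac14\ind(z)$ for any path $z$ from $\alpha$ to $\theta$, and $w(\chi\alpha)=w(\alpha)-\frac14$. The homology of $\chi$ is spanned by $\theta$. Extending scalars to $\Q(\!(x^{-1})\!)$ and filtering by powers of $x$ therefore shows that $\hC^\pi$ is local, and that the morphisms of Theorem \ref{input} induce local maps.

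Consequently the local equivalence class of $\hC^\pi(Y,K)$, for small $\pi$, depends only on the homology concordance class of $(Y,K)$. Connected sums correspond to tensor products over $\cR$. We write $\hC^\pi(Y)=\hC^\pi(Y,O)$, where $O$ is an unknot in a ball. A homology cobordism gives a homology concordance of such unknots, by taking a thin tube along an arc.

\section{Homology Cobordism Homomorphisms}\label{construction}

\subsection{Definition of $\varphi_j$ and $\psi_{t,\ell}$}

Graded summands of finitely generated graded free $\cR$-modules are free, by the graded Nakayama lemma. So every complex is a finite sum of indecomposable complexes. In such a decomposition of a local complex $D$, exactly one summand has non-zero homology over $\Q(x)$. We call it the {\it core} $D^\circ$. It is local, and locally equivalent to $D$.

\begin{lemma}\label{core}
Every endomorphism of $D^\circ$ is a rational multiple of the identity plus a nilpotent map. The isomorphism class of $D^\circ$ depends only on the local equivalence class of $D$.
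\end{lemma}
\begin{proof}
The algebra ${\rm End}(D^\circ)$ is finite dimensional over $\Q$ and has no non-trivial idempotents. So it is a local ring with nilpotent maximal ideal. Its action on $H(\overline{D^\circ}\otimes\Q(x))$ is an algebra homomorphism to $\Q(x)$. The image is algebraic over $\Q$, and hence is $\Q$. The kernel is therefore the maximal ideal, which proves the first claim. In particular, local endomorphisms of a core are invertible. A local equivalence induces local maps in both directions between any two choices of cores. Both composites are invertible, so the cores are isomorphic.
\end{proof}

Let $V$ be the valuation ring of series $\sum c_i\lambda^{r_i}$ with $c_i\in\Q$ and $0\leq r_i\to\infty$. Let $\fm$ be its maximal ideal. By Smith normal form, a finitely generated free $\Z/2$-graded complex $E$ over $V$ is a sum of copies of $V$ and of {\it bars} $V\xrightarrow{\lambda^\ell}V$ of {\it lengths} $\ell\geq0$. For $\ell>0$, let $n_\ell(E)$ be the number of bars of length $\ell$ with odd source, minus the number with even source.

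There is an intrinsic description. Let $Z_\ell$ and $Z_\ell^+$ be the images in $E/\fm E$ of $d^{-1}(\lambda^\ell E)$ and $d^{-1}(\lambda^\ell\fm E)$. The sources of the bars of length $\ell$ form a basis of $Z_\ell/Z_\ell^+$. For an even chain map $f:E\to E$, define
\[T_\ell(f)=-\str\big(f\text{ on }Z_\ell/Z_\ell^+\big)\in\Q,\]
where $\str$ is the even trace minus the odd trace. Then $T_\ell$ is $\Q$-linear and vanishes on nilpotent maps. For an idempotent $e$, we have $T_\ell(e)=n_\ell(eE)$.

Given a decomposition of $E$, let $N_\ell$ be the projection of $E/\fm E$ onto the span of the sources of the bars of length $\ell$. If $\bar f$ denotes $f$ mod $\fm$, then $T_\ell(f)=-\str(\bar fN_\ell)$.

\begin{lemma}\label{leibniz}
Let $E$ and $E'$ be decomposed as above. For every even chain map $f$ from $E\otimes E'$ to itself,
\[T_\ell(f)=-\str\big(\bar f\circ(N_\ell\otimes1+1\otimes N'_\ell)\big).\]
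\end{lemma}
\begin{proof}
Write $E\otimes E'$ as a sum of tensor products of elementary summands. Both sides are sums over the diagonal blocks of $f$, and these blocks are chain maps. So we may assume that $E$ and $E'$ are elementary. The formula is immediate if either is a copy of $V$. Changing the parity of a factor negates both sides. We may thus assume that $du=\lambda^py$ and $du'=\lambda^qy'$, with $u,u'$ even and $p\leq q$.

The tensor product is then a sum of two bars of length $p$:
\[
u\otimes u'\longrightarrow y\otimes u'+\lambda^{q-p}u\otimes y',\qquad
u\otimes y'\longrightarrow y\otimes y'.
\]
In this basis, $\bar f$ has the same diagonal entry $A$ at both ends of the first bar, and the same entry $B$ at both ends of the second. So $-T_p(f)=A-B$, and $T_\ell(f)=0$ for $\ell\neq p$.

If $p<q$, this basis agrees with the product basis modulo $\fm$. Then $\str(\bar f(N_p\otimes1))=A-B$ and $\str(\bar f(1\otimes N_q'))=A-A=0$. If $p=q$, the operator $N_p\otimes1+1\otimes N_p'$ is $2$ on $u\otimes u'$, the identity on the odd part, and $0$ on $y\otimes y'$. The supertrace is then $2A-(A+B)=A-B$.
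\end{proof}

For $t>0$, define $\sigma_t:\cR\to V$ by $x\mapsto\lambda^t$ and $\lambda^r\mapsto\lambda^r$. Define $\sigma_0$ by $x\mapsto\lambda$ and $\lambda^{>0}\mapsto0$. We write $\sigma_tD$ for the corresponding base change.

\begin{prop}\label{additive}
For $t\geq0$ and $\ell>0$, the local equivalence invariant $n_\ell(\sigma_tD^\circ)$ is additive under tensor products.
\end{prop}
\begin{proof}
We may assume that $D$ and $D'$ are their own cores. Let $e\in{\rm End}(D\otimes D')$ be the projection onto a core. Let $e_1\in{\rm End}(D)$ be its partial supertrace over $D'$, that is, the composite
\[
D\longrightarrow D\otimes D'\otimes D'^*\xrightarrow{\,e\otimes1\,}D\otimes D'\otimes D'^*\longrightarrow D.
\]
The outer arrows are coevaluation and evaluation, with the Koszul sign. All three arrows are even chain maps of weight zero. By Lemma \ref{core}, $e_1$ is $c\cdot{\rm id}$ plus a nilpotent map. Its supertrace is $c$, since $D$ has Euler characteristic $1$. This supertrace also equals $\str(e)$, the Euler characteristic of $(D\otimes D')^\circ$. So $c=1$, and $T_\ell(\sigma_te_1)=n_\ell(\sigma_tD)$. The same reasoning applies to the partial supertrace $e_2$ over $D$. By Lemma \ref{leibniz},
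\[
n_\ell\big(\sigma_t(D\otimes D')^\circ\big)=T_\ell(\sigma_te)
=-\str(\bar e_1N_\ell)-\str(\bar e_2N_\ell')
=n_\ell(\sigma_tD)+n_\ell(\sigma_tD').\qedhere
\]
\end{proof}

\begin{definition}
For small admissible $\pi$, set
\[\varphi_j(Y)=n_j\big(\sigma_0\hC^\pi(Y)^\circ\big),\qquad
\psi_{t,\ell}(Y)=n_\ell\big(\sigma_t\hC^\pi(Y)^\circ\big).\]
\end{definition}

By Theorem \ref{input} and Proposition \ref{additive}, these are homomorphisms on $\Th$. The same formulas extend them to the homology concordance group of knots.

\subsection{Properties of $\varphi_j$ and $\psi_{t,\ell}$}

The graded complex $\overline D$ of a local complex is a sum of one copy of $\Q[x]$ and of pieces $\Q[x]\xrightarrow{x^j}\Q[x]$ with $j\leq\ord(D)$. These pieces give the bars of $\sigma_0D$.

\begin{lemma}\label{small-t}
Suppose that all positive exponents of $\lambda$ in the differential of a local complex $D$ are at least $r$, and that $t\cdot\ord(D)<r$. Then the length of every bar of $\sigma_tD$, and hence of $\sigma_tD^\circ$, lies in $t\Z$.
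\end{lemma}
\begin{proof}
Let $D$ have rank $2N+1$. The lengths less than $r$ are determined by the differential modulo $\lambda^r$. They therefore include the $N$ numbers $jt$ coming from the pieces of $\overline D$. There are at most $N$ bars in all.
\end{proof}

Next we express $v_0$ through sections of $\bL$. The next lemma is used for the cylinder and for the orbifold of Section \ref{seifert}. In both cases we have a pair $(X,S)$ with an outgoing end modelled on $(Y,K)$. We consider regular moduli spaces $\cM_i(\beta)$ of dimension $i$, rounded energy zero and irreducible outgoing limit $\beta$. They are compact up to breaking off trajectories of rounded energy zero between irreducible critical points. For the cylinder, we take a linear combination of such spaces whose incoming limits form a homogeneous $d_0$-cycle $\alpha$.

Fix a point of $S$ in a compact region on which all these solutions are irreducible. Let $s_1,s_2,\dots$ be generic sections of $\bL$ over the irreducible configurations on that region. Let $\cN^k_i(\beta)\subset\cM_{2k+i}(\beta)$ be the common zero set of $s_1,\dots,s_k$, and put
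\[\gamma_k=\sum_\beta\#\cN_0^k(\beta)\,\beta\in C_\Q.\]
For the cylinder, $\gamma_0=\alpha$.

\begin{lemma}\label{divisor}
Each $\gamma_k$ is a $d_0$-cycle, and $[\gamma_k]=\pm v_0^k[\gamma_0]$ in $H(C_\Q,d_0)$.
\end{lemma}
\begin{proof}
The maps $d_0$ and $v_0$ commute, by $\widetilde d^2=0$ and Lemma \ref{low}. Counting the ends of $\cN_1^k(\beta)$ gives $d_0\gamma_k=0$.

The definition of $H$ uses trivializations of $\bL$ at the critical points. Parallel transport along a ray in $S$ running out of the outgoing end turns them into a unit section $\xi$ of $\bL$ on our moduli spaces. Modify this transport in the same way as the holonomy maps of \cite[Appendix A]{DS}. Then $\xi$ is multiplied by $H(B)^{-1}$ when a trajectory $B$ breaks off at the outgoing end. Breaking at the incoming end does not affect $\xi$.

The number $\#\cN_0^k(\beta)$ is the winding number of $s_k/\xi$ along the boundary of a large truncation of the surface $\cN_2^{k-1}(\beta)$. Compute it by counting preimages of a generic ray in $\C$. There are four kinds of faces.
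\begin{itemize}
\item The faces $\cN_0^{k-1}\times\breve\cM_1$ contribute degrees of $H$, and give $\pm v_0\gamma_{k-1}$.
\item On the faces $\cN_1^{k-1}\times\breve\cM_0$ we have $H=1$. They give $\pm d_0\eta$, where $\eta$ counts the preimages of the ray in $\cN_1^{k-1}$.
\item The incoming faces $\breve\cM_0\times\cN_1^{k-1}$ cancel, because $d_0\alpha=0$.
\item On the incoming faces $\breve\cM_1\times\cN_0^{k-1}$, the function is locally constant and misses the ray.
\end{itemize}
Thus $[\gamma_k]=\pm v_0[\gamma_{k-1}]$.
\end{proof}

\begin{prop}\label{order}
For small admissible $\pi$, we have $\ord\hC^\pi(Y)\leq\iota(Y)$.
\end{prop}
\begin{proof}
By Lemma \ref{low}, the complex $\overline{\hC^\pi(Y)}$ is the sum of $\Q[x]\theta$ and the cone of the injective map $x-v_0$ on $C_\Q[x]$. Its torsion homology is therefore $H(C_\Q,d_0)$, with $x$ acting as $v_0$.

Since $\pi_1(Y\setminus O)=\pi_1(Y)*\Z$, conjugating the meridian to ${\rm diag}(i,-i)$ identifies $\fX(Y,O)$ with the circle quotient of the domain in Definition \ref{iota}. So $\bL$ has $g=\iota(Y)$ sections with no common zero on $\fX(Y,O)$. Extend them to the irreducible configurations on $[-1,1]\times Y$. Their joint norm is bounded below on a neighborhood of the compact set $\fX(Y,O)$, and this persists for nearby generic smooth sections. By Lemma \ref{low}, the spaces $\cN^g_0$ of the cylinder are empty for small $\pi$. Lemma \ref{divisor} now shows that $v_0^g=0$ on $H(C_\Q,d_0)$.
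\end{proof}

\begin{proof}[Proof of Theorem \ref{homs}]
Part (i) holds because the complexes are finitely generated. Part (ii) follows from Proposition \ref{order}, since the core is a summand.
\end{proof}

\section{Seifert Fibered Spaces and the $R$-invariant}\label{seifert}

Let $Y=\Sigma(a_1,\dots,a_n)$, and put $r=\frac1{2a}$. The manifold $Y$ bounds the negative definite orbifold $W=(Y\times D^2)/S^1$, which has $b_1=0$. The orbifold line bundles on $W$ are the powers of one bundle $L$, and $c_1(L)^2=-\frac1a$. We use three known facts about non-singular connections. Here $\cs$ is the ordinary Chern--Simons functional, whose differences compute $\kappa$ mod $\Z$.
\begin{itemize}
\item[(F1)] $\fX(Y)$ is a Morse--Bott critical set. Its components have dimension at most $2n-6$, and their Floer indices have the same parity \cite{FS90}. Each component has a Morse function with critical points of even index only \cite{KK}.
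\item[(F2)] The adjoint of a flat connection on $Y$ extends to a flat connection on some $\R\oplus L^e$ over $W$. Hence its value of $\cs$ is $\pm\frac{e^2}{4a}$ mod $\Z$ \cite{FS90}.
\item[(F3)] The reducible ASD connection $B$ on $L\oplus\C$ has $\kappa(B)=\frac1{4a}$ and index $2b-3$ \cite{FS85,NZ}.
\end{itemize}
By (F2), all exponents of $\lambda$ in $\hC^\pi(\pm Y)$ are multiples of $r$. We write
\[v=\sum_{l\geq0}\lambda^{lr}v_l,\qquad\delta_1=\sum_{l\geq1}\lambda^{lr}\delta^{(l)}.\]

\subsection{The Complex of a Seifert Fibered Space}

\begin{lemma}\label{shape}
For a suitable metric on $(Y,O)$, there are arbitrarily small admissible perturbations such that:
\begin{itemize}
\item[(i)] all irreducible critical points have the same parity, so that $d=0$;
\item[(ii)] no broken trajectory ending at $\theta$ has rounded energy $2r$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) holds for any metric. The space $\fX(Y,O)$ is an $S^2$-bundle over $\fX(Y)$. By Mayer--Vietoris, the connected sum with $(S^3,O)$ raises the dimension of the twisted $H^1$ by two, so this critical set is also Morse--Bott. By the index formula and additivity of $\rho$-invariants, the indices of its components differ from those of $\fX(Y)$ by a constant.

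Pull back the Morse functions of (F1), and add small height functions on the critical fibers. This gives a Morse function on $\fX(Y,O)$ with only even indices. Approximate it in $C^2$ by a holonomy perturbation $f$ vanishing near $\theta$, using the density of such functions on compact submanifolds \cite[Section 3]{KM11}. For small $\epsilon>0$, the irreducible critical points of $\CS+\epsilon f$ are non-degenerate and have one parity. A further small perturbation makes the trajectory spaces regular without changing the critical points.

For (ii), give $Y\#(S^3,O)$ a neck $S^2\times[0,J]$. We claim that, for large $J$, every unperturbed instanton $A$ with $\kappa(A)\leq\frac14$ satisfies
\begin{equation}\label{modZ}
\kappa(A)\equiv\cs(\rho)-\cs(\rho')\mod\Z,
\end{equation}
where $\rho,\rho'$ are the restrictions of its limits to $\pi_1(Y)$. This congruence automatically holds modulo $\frac12\Z$.

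On one of the regions $\R\times S^2\times[j,j+1]$ we have $\|F_A\|^2_{L^2}=O(1/J)$. Cover this region by a line of pieces of unit size, and patch Uhlenbeck gauges on them. The pieces are simply connected with connected overlaps, so we obtain a gauge in which the connection form has squared $L^2_1$ norm $O(1/J)$. Cut off this form, and fill in both sides with the trivial connection. This gives connections $A'$ on $\R\times Y$, from $\rho$ to $\rho'$, and $A''$ on $\R\times(S^3,O)$, from $\theta$ to $\theta$. They satisfy
\[\kappa(A)=\kappa(A')+\kappa(A'')+O(1/J),\qquad|\kappa(A'')|\leq\tfrac14+O(1/J).\]
Both $\kappa(A'')$ and $\kappa(A)-\kappa(A')$ lie in $\frac12\Z$. So both vanish for large $J$, which proves \eqref{modZ}.

Fix such a $J$, and suppose that (ii) fails along a sequence $\pi\to0$. There is too little energy for bubbling. A subsequence of the broken trajectories therefore converges to a chain of unperturbed instantons with total $\kappa$ equal to $\frac2{4a}$. Consecutive instantons have limits in the same component of the space of flat connections, and the chain ends at $\theta$. Summing \eqref{modZ} gives a flat connection on $Y$ with $\cs\equiv\frac2{4a}$ mod $\Z$. This contradicts (F2), since $\pm e^2\not\equiv2$ mod $4$.
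\end{proof}

From now on, the complex of $Y$ is defined using a sufficiently small perturbation of this kind.

\begin{prop}\label{FS}
If $b$ is even, then $\delta^{(1)}v_0^{b-1}\neq0$.
\end{prop}
\begin{proof}
Push a disc bounded by $O$ into $W$, and attach a cylindrical end. Consider connections on $L\oplus\C$ with fixed determinant, singular along the resulting surface $S$, modulo gauge transformations of determinant one. Let $\cM$ be the moduli space with limit $\theta$ and energy $r$.

{\bf Step 1:} {\it The reducibles.}
The surface $S$ is null-homologous. So the reducible given by the ordered splitting $L^e\oplus L^{1-e}$ has energy $(2e-1)^2r$. Thus $\cM$ contains exactly two reducibles $A_+$ and $A_-$.

To compare them, deform $B$ to be trivial on the end and near $S$. For a unit vector $u\in\mathfrak{su}(2)$, insert along $S$ the flat singular connection with meridional holonomy $\exp(\frac\pi2u)$. This gives a family $A_u$ parametrized by $S^2$. If $u_0$ spans the Lie algebra of the stabilizer of $B$, then $A_{\pm u_0}$ is joined to $A_\pm$ through reducibles.

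By (F3), the index of $B$ is $I-\R u_0$, where $I$ has virtual complex dimension $b-1$. Capping off $S$ by a disc in the end glues in a fixed operator, and turns the pair into $W\#(S^4,S^2)$. The flat connection on $(S^4,S^2)$ with axis $u$ has zero kernel and cokernel $\R u$. By the connected sum formula for indices, the index bundle of our family is
\begin{equation}\label{family}
(I-\R u_0)+\mathfrak{su}(2)-\R u=(I-\R u_0)+u^\perp.
\end{equation}
This identification is equivariant for the stabilizer of $B$. In particular, $\cM$ has dimension $2b-1$, and the normal index at $A_\pm$ has complex dimension $b$.

Extend $\pi$ to a small perturbation on $W$. Since $b_1=b^+=0$, there are still exactly two reducibles. Their normal index is positive, so as in \cite[Section 4]{D} we may take them, and all irreducible solutions, to be regular. Then each of $A_\pm$ has a neighborhood which is a cone on ${\bf CP}^{b-1}$, and $\bL$ restricts to the Hopf bundle on each link.

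{\bf Step 2:} {\it The two links contribute with the same sign.}
At $u=\pm u_0$, the determinant line has a preferred orientation: orient the real line by $u$, and use rotation about $u$ as the complex structure on the rest. This rotation also defines the complex structure of $\bL$. So with the preferred orientations, $c_1(\bL)^{b-1}$ takes the same value $\pm1$ on the two links.

Now orient \eqref{family} continuously over $S^2$, by keeping the orientation of $I-\R u_0$ fixed and orienting $u^\perp$ by rotation about $u$. Suppose this is the preferred orientation at $u_0$. At $-u_0$, the preferred orientation conjugates $I$ and reverses $\R u_0$. So it differs from the continuous one by $(-1)^{b-1}\cdot(-1)=1$. The moduli space is oriented by a trivialization of the determinant line over the configuration space. Hence $c_1(\bL)^{b-1}$ evaluates to $\pm2$ on the union of the two links.

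{\bf Step 3:} {\it The ends.}
Remove the two cones from $\cM$, and cut down by $b-1$ generic sections of $\bL$. The result is a 1-manifold whose boundary points have signed count $\pm2$.

A bubble at the cone point of order $a_i$ has energy at least $2/a_i>r$, and any other bubble has energy at least $1$. So there is no bubbling. All rounded energies are non-negative multiples of $r$. By Lemma \ref{low}, a non-constant broken trajectory ending at $\theta$ has positive rounded energy. Thus in any broken limit, the part on the cylinder has rounded energy $r$ and the part on $W$ has rounded energy zero. The latter has an irreducible limit, because $r\notin\Z$. The same observations verify the compactness assumed in Lemma \ref{divisor}.

By a dimension count, the ends of our 1-manifold are the points of $\cN_0^{b-1}(\beta)\times\breve\cM_0(\beta,\theta)$. So $\delta^{(1)}\gamma_{b-1}=\pm2$. Since $d=0$, Lemma \ref{divisor} gives $\gamma_{b-1}=\pm v_0^{b-1}\gamma_0$.
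\end{proof}

Now suppose that $Y$ is extremal, and put $m=n-1=b$. Since $\delta_1\neq0$, all generators of $C$ are odd, and so $\delta_2=0$. Thus $\hd$ vanishes on the even part of $\hC^\pi(Y)$, and
\begin{equation}\label{two-term}
\hd\alpha=\chi(x-v)\alpha-\delta_1(\alpha)\theta.
\end{equation}
We have $\iota(Y)\leq m$ by \eqref{iota-bd} and (F1). Proposition \ref{order}, Proposition \ref{FS} and Lemma \ref{shape}(ii) give, respectively,
\begin{equation}\label{three}
v_0^m=0,\qquad\delta^{(1)}v_0^{m-1}\neq0,\qquad\delta^{(1)}v_0^{m-1}v_1=0.
\end{equation}
The rest of this section is algebra.

\subsection{Direct Summands}

For irrational $t>0$, a number $pr+qt$ determines the integers $p$ and $q$. By Theorem \ref{homs}(i), we may define a homomorphism
\[f_{r,t}=\sum_{\substack{p,q\in\Z\\ pr+qt>0}}p\cdot\psi_{t,\,pr+qt}:\Th\to\Z.\]

\begin{prop}\label{one}
If $Y$ is extremal, then $f_{r,t}(Y)=1$ for all irrational $t>r/m$ sufficiently close to $r/m$.
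\end{prop}
\begin{proof}
Let $C$ have rank $N$. The sum of the lengths of the bars of $\sigma_t\hC^\pi(Y)$ is the least valuation of a maximal minor of the $(N+1)\times N$ matrix \eqref{two-term}. By Cramer's rule, these minors are, up to sign, $P=\det(x-v)$ and the entries of $PF$, where
\[F=\delta_1(x-v)^{-1}=\sum_{k\geq1}\delta_1v^{k-1}x^{-k}.\]
The monomial $\lambda^sx^k$ has valuation $s+kt$. We first take $t=t_0=r/m$, which is less than $\frac12$. The polynomial $P$ is monic in $x$ and homogeneous of weight $N/2$. So $x^N$ is its unique monomial of least valuation.

The coefficient of $\lambda^{lr}x^{-k}$ in $F$ is a sum of products
\[\delta^{(l_0)}v_0^{k_0}\,v_{l_1}v_0^{k_1}\cdots v_{l_h}v_0^{k_h},\qquad l_i\geq1,\quad\sum l_i=l,\quad\sum(k_i+1)=k.\]
By \eqref{three}, a non-zero product has every $k_i\leq m-1$. Hence $k\leq(h+1)m\leq lm$. Equality forces $l_i=1$ and $k_i=m-1$ for all $i$. By \eqref{three} again, such a product is non-zero exactly when $h=0$. So $\lambda^rx^{-m}$ occurs in $F$, and every other monomial of $F$ has positive valuation at $t_0$.

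It follows that the monomials of least valuation at $t_0$ in the maximal minors are exactly $x^N$ and $\lambda^rx^{N-m}$. The minors contain finitely many monomials. So for $t$ slightly greater than $t_0$, the lengths of the bars add up to $r+(N-m)t$.

Write $\hC^\pi(Y)=\hC^\pi(Y)^\circ\oplus D'$. The complex $\overline{D'}$ is acyclic over $\Q(x)$, and the differential of $D'$ vanishes on the even part. So this differential is given by a square matrix whose determinant is homogeneous and contains a pure power $x^{N'}$. For $t<\frac12$, that determinant has valuation $N't$. The lengths of the bars of the core therefore add up to $r+(N-N'-m)t$. Each of them is also a length for $\hC^\pi(Y)$, and so lies in $r\Z+t\Z$. Each bar has odd source. Taking the coefficient of $r$ gives $f_{r,t}(Y)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{summand}]
Order the collection as $Y_1,Y_2,\dots$ so that the numbers $r_i/m_i$ decrease strictly. Choose $t_i$ for $Y_i$ as in Proposition \ref{one}, with $t_i<r_{i-1}/m_{i-1}$ if $i>1$. Put $f_i=f_{r_i,t_i}$. Then $f_i(Y_i)=1$. For $j<i$ we have $m_jt_i<r_j$, so $f_i(Y_j)=0$ by Lemma \ref{small-t}.

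If the collection is infinite, then $t_i\to0$. The same lemma then shows that, for any homology sphere $Y$, we have $f_i(Y)=0$ for all large $i$. So $f=(f_i)$ is a homomorphism $\Th\to\bigoplus_i\Z$. The vectors $f(Y_i)$ form a triangular system with ones on the diagonal, and hence a basis. Sending $f(Y_i)$ to $[Y_i]$ defines a section of $f$.
\end{proof}

\subsection{The Subgroups $\Theta_g$}

\begin{lemma}\label{lower}
Let $Y$ be extremal and $c\geq1$. Let $D=\hC^\pi(Y)^{\otimes c}\otimes E$, where $E$ is a possibly empty tensor product of Floer complexes whose positive exponents of $\lambda$ all exceed $r$. Then every complex $D'$ locally equivalent to $D$ has $\ord(D')\geq m$.
\end{lemma}
\begin{proof}
Let $F:D\to D'$ and $F':D'\to D$ be local maps. Let $P:D\to\cR$ take the coefficient of $\theta\otimes\dots\otimes\theta$. Only the maps $\delta_1$ contribute to $P\hd$, so it is divisible by $\lambda^r$. Write
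\[PF'\hd\equiv\lambda^r\omega\mod\lambda^{>r},\qquad\omega\in{\rm Hom}_{\Q[x]}(\overline{D'},\Q[x]).\]
Since $\hd^2=0$, the cochain $\omega$ is a cocycle. It is odd, so its class is torsion. Suppose that $\ord(D')<m$. The dual of $\overline{D'}$ has the same torsion exponents as $\overline{D'}$, so $x^{m-1}\omega=\eta\hd$ for some cochain $\eta$ on $\overline{D'}$. We extend $\eta$ to $D'$ using a basis.

Define $j:\hC^\pi(Y)\to D$ by $j(z)=z\otimes\theta\otimes\dots\otimes\theta$. This is a chain map modulo $\lambda^{>r}$, because $\hd\theta=0$ for $Y$ and $\hd\theta\equiv0$ in the factors of $E$. Hence
\[\Phi=(x^{m-1}PF'-\lambda^r\eta)Fj\]
satisfies $\Phi\hd\equiv0$ mod $\lambda^{>r}$. Since $F'F$ is local and has weight zero, $\Phi(\theta)\equiv ux^{m-1}$ mod $\lambda^{>0}$ for a non-zero rational number $u$.

Let $y$ be the row vector $\Phi\chi$ on $C$. By \eqref{two-term},
\[y(x-v)\equiv u\,x^{m-1}\lambda^r\delta^{(1)}\mod\lambda^{>r}.\]
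Since $\det(x-v_0)\neq0$, the lowest power of $\lambda$ in $y$ is $\lambda^r$. Its coefficient is
\[u\,x^{m-1}\delta^{(1)}(x-v_0)^{-1}=u\sum_{k=0}^{m-1}x^{m-2-k}\delta^{(1)}v_0^k.\]
This must be a polynomial in $x$. But its $x^{-1}$ term is non-zero by \eqref{three}, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{filtration}]
Let $Y$ be extremal with $n$ singular fibers. By Lemma \ref{lower} and Proposition \ref{order}, its core has order exactly $n-1$. All bars have odd source, so
\[\varphi_{n-1}(Y)>0,\qquad\varphi_j(Y)=0\quad\text{for }j\geq n.\]
By Theorem \ref{homs}, $(\varphi_j)_{j>g}$ takes values in the direct sum and vanishes on $\Theta_g$. Extremal spheres exist for every odd $n\geq3$ by Example \ref{sylvester} below, so the image has infinite rank. The image is free abelian, so the surjection onto it splits. This proves (i).

For (ii), suppose that $\sum c_i[Y_i]\in\Theta_{n-2}$, where the sum is finite and non-empty and all $c_i\neq0$. We may assume that $Y_1$ has the largest product $a$ and that $c_1>0$. The complex of this sum is locally equivalent to a complex $D$ as in Lemma \ref{lower}, with $Y=Y_1$. On the other hand, $\iota$ does not depend on orientation, so the class is represented by a connected sum of homology spheres with $\iota\leq n-2$. By Proposition \ref{order}, the tensor product of their complexes has order at most $n-2<m$. This contradicts Lemma \ref{lower}.
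\end{proof}

Corollary \ref{genus} follows from Theorem \ref{filtration}, the bounds \eqref{iota-bd}, and the Heegaard splittings of genus $n-1$ mentioned in the introduction.

\begin{example}\label{sylvester}
Let $a_1,\dots,a_{n-1}$ be the first terms of Sylvester's sequence $2,3,7,43,\dots$, in which each term is one more than the product of its predecessors. If $A$ is their product, then $\sum_{i<n}1/a_i=1-1/A$. For $k\geq1$, put $a_n=kA-1$. Then
\[\sum_{i<n}\frac1{a_i}+\frac k{a_n}=1+\frac1a.\]
Multiplying by $a$ and reducing modulo each $a_i$ shows that $\beta_i=a_i-1$ for $i<n$, and that $\beta_n=a_n-k$. So $b=n-1$ by \eqref{R}, and these spheres are extremal for odd $n$.

For $n=3$ we get $\Sigma(2,3,6k-1)$. For $n=5$ we get $\Sigma(2,3,7,43,1806k-1)$. The latter spheres span a $\Z^\infty$ summand of $\Th$, no non-zero element of which is a sum of classes of Heegaard genus at most three.
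\end{example}

The arguments above do not decide whether Theorem \ref{summand} extends to all Seifert fibered homology spheres with $R>0$. Nor do they decide whether $\Theta_g/\Theta_{g-1}$ is non-zero for odd $g$.

\section{Repeated Values of $\Gamma_Y$}\label{Gamma}

This section uses the non-singular Floer complex of \cite[Section 2]{D}. Its generators are lifted so that they have integer degrees and real values of $\cs$. It carries operators $U$, $D_1$ and $D_2$ with $D_1d=0$ and $dU-Ud=D_2D_1$. The map $U$ counts trajectories in a codimension four divisor, defined by two sections of a rank three complex bundle over the irreducible configurations on $[-1,1]\times Y$.

The {\it level} of a chain is the largest value of $\cs$ among its generators. For $k\geq1$, call a chain $\alpha$ of degree $4k-3$ {\it $k$-special} if
\[d\alpha=0,\qquad D_1U^j\alpha=0\ \text{ for }j<k-1,\qquad D_1U^{k-1}\alpha\neq0.\]
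By \cite[Subsection 3.1]{D}, $\Gamma_Y(k)$ is the limit, as $\pi\to0$, of the least level of a $k$-special chain. Rounding the levels does not change this limit. We use rounded levels, and perturbations for which all trajectory spaces are regular. Let $d_0$ and $U_0$ be the level-preserving parts of $d$ and $U$.

\begin{proof}[Proof of Theorem \ref{gap}]
We first show that $U_0^m$ vanishes on $d_0$-homology for small $\pi$. The proof of Lemma \ref{low} applies without change. So trajectories of rounded energy zero do not bubble or break at the trivial connection, and they stay near $\fX(Y)$. Count those of index $4m$ which lie in $m$ generic divisors on $[-1,1]\times Y$. Translating the divisors apart gives a chain homotopy from this count to a non-zero multiple of $U_0^m$, because the only other ends of the one-parameter moduli spaces are those counted by $d_0$.

The compact semialgebraic set $\fX(Y)$ has dimension less than $4m$. We can therefore choose the divisors so that their intersection misses a neighborhood of $\fX(Y)$, and this persists under small changes of the sections. For small $\pi$ the count is then zero.

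We may assume that $\Gamma_Y(i+m)$ is finite. Let $\alpha$ be an $(i+m)$-special chain of level $s$. Its level $s$ part $\alpha_s$ is a $d_0$-cycle, so $U_0^m\alpha_s=d_0\beta$ for a chain $\beta$ supported at level $s$. Thus
\[\alpha'=U^m\alpha-d\beta\]
has level at most $s-\tau$. It is a cycle, because $D_1U^j\alpha=0$ for $j<m$. For reasons of parity, $D_1U^jD_2=0$ for all $j$. By induction, $D_1U^jd=0$ for all $j$. Hence $D_1U^j\alpha'=D_1U^{j+m}\alpha$, and $\alpha'$ is $i$-special. Minimizing over $\alpha$ and letting $\pi\to0$ gives $\Gamma_Y(i)\leq\Gamma_Y(i+m)-\tau$.
\end{proof}

\end{document}
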